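\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\orb}{\mathcal O}
\newcommand{\C}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\lu}{\mathrm{LU}}
\newcommand{\rd}{\mathrm{RD}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}

\begin{document}
\title{Pseudo-Anosov flows from leftmost universal circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

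\begin{abstract}
Let $\varphi$ be a non $\R$-covered Anosov flow with orientable foliations on a closed hyperbolic 3-manifold. Buckminster showed that the leftmost universal circle of its unstable foliation parametrizes an invariant sphere-filling curve, and asked whether this circle comes from a pseudo-Anosov flow. We prove that the circle is equivariantly homeomorphic to the flow space boundary of a quasigeodesic pseudo-Anosov flow, and that the curve is the Cannon--Thurston map of that flow. The new flow is singular and has no branching leaves. As a corollary, the manifold carries at least three non-isotopic quasigeodesic pseudo-Anosov flows.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When a closed hyperbolic 3-manifold fibers over the circle, a single circle plays three roles. It is the ideal boundary of each lifted fiber. It is the boundary of the orbit space of the pseudo-Anosov suspension flow. Finally, it is the domain of the sphere-filling curve of Cannon and Thurston \cite{CT}.

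Thurston's universal circles extend the first role to taut foliations, and Calegari--Dunfield \cite{CD} attach to every cooriented taut foliation with hyperbolic leaves a canonical \emph{leftmost} universal circle. It has long been hoped that the second role extends as well. Landry--Minsky--Taylor proved that the flow space boundary of an almost transverse pseudo-Anosov flow is a universal circle, and conjectured a converse \cite[Conjecture 1.5]{LMT}. Flows have been built from universal circles for $\R$-covered foliations \cite{Cal00,Fen02} and for foliations with one-sided branching \cite{Cal03}. With two-sided branching, Calegari obtained a pair of genuine laminations \cite{Cal06}, but not a flow. Huang \cite{Hua} and Landry--Taylor \cite{LT} identify the universal circle of a depth one or finite depth foliation when a transverse flow without perfect fits is given in advance.

The unstable foliation $W^u$ of a non $\R$-covered Anosov flow $\varphi$ falls under none of these identifications. By Buckminster--Taylor \cite{BT}, its leftmost circle is not the flow space boundary of $\varphi$. Buckminster \cite{Buc} proved that this circle nevertheless plays the third role, since it admits a Cannon--Thurston map. That work leaves the following open.

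\begin{question}\label{q:main}
Is the action on the leftmost universal circle of $W^u$ conjugate to the action on the flow space boundary of a pseudo-Anosov flow?
\end{question}

We answer this affirmatively by constructing the flow.

\subsection*{Results}
Throughout, $M$ is a closed oriented hyperbolic 3-manifold, $\Gamma=\pi_1(M)$, and $\varphi$ is a non $\R$-covered Anosov flow on $M$ such that $W^u$ is oriented and cooriented. We write $\C$ for the leftmost universal circle of $W^u$, and $\pi_\lambda$ for its monotone maps. We write $f\colon\C\to S^2_\infty$ for the Cannon--Thurston map of \cite{Buc}. Pseudo-Anosov flows are understood in the topological sense.

\begin{thm}\label{thm:main}
There is a quasigeodesic pseudo-Anosov flow $\psi$ on $M$ and a $\Gamma$-equivariant homeomorphism $\C\cong\partial\orb_\psi$ with the following properties.
\begin{enumerate}
\item The map $f$ is the Cannon--Thurston map of $\psi$.
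\item Each gap of each $\pi_\lambda$ is spanned by a stable leaf of $\psi$, by an unstable leaf of $\psi$, or by one of each with a common ideal point.
\item The stable and unstable leaf spaces of $\psi$ are Hausdorff, and $\psi$ has a singular orbit.
\end{enumerate}
\end{thm}

By \cite[Theorem 1.5]{BFM}, the flow $\psi$ is unique up to orbit equivalence. Reversing the orientation of the unstable leaves gives the same theorem for the rightmost circle, and hence a second flow.

\begin{cor}\label{cor:three}
The flow $\varphi$ and the flows given by the leftmost and rightmost circles are three quasigeodesic pseudo-Anosov flows on $M$, no two of which are orbit equivalent by a homeomorphism homotopic to the identity.
\end{cor}

We also describe the fibers of $f$ in terms of the perfect fits of $\varphi$, and use this to decide which closed orbits of $\varphi$ persist in $\psi$ (Corollary \ref{cor:orbits}).

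The question posed in \cite[Question 1.3]{Buc} asks for more than Question \ref{q:main}. It asks that $\psi$ be almost transverse to $W^u$, and that the two circles be isomorphic as universal circles. We do not prove almost transversality. Part (2) of Theorem \ref{thm:main} shows that the gaps have the form that it predicts.

\subsection*{$\R$-covered case}
An $\R$-covered Anosov flow with orientable foliations on $M$ has a regulating pseudo-Anosov flow \cite{Cal00,Fen02}. That flow is singular and quasigeodesic and has no perfect fits \cite{Fen12}, so its leaf spaces are Hausdorff. Together with Theorem \ref{thm:main}, this gives the following.

\begin{cor}\label{cor:all}
A closed oriented hyperbolic 3-manifold that carries an Anosov flow with orientable foliations also carries a singular quasigeodesic pseudo-Anosov flow with Hausdorff leaf spaces.
\end{cor}

\subsection*{Proof strategy}
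Each gap of $\pi_\lambda$ contains a distinguished section, which cuts it into a left half and a right half. The left halves generate one lamination of $\C$, and the right halves generate another. These are a variant of Calegari's laminations \cite{Cal06}. We must show that they fill the disk and that they determine a flow.

We first prove that the two laminations account for every identification made by $f$. Since the image of $f$ is a sphere, Moore's theorem then forces each of them to fill. The main step is to prove that two crossing chords never have the same image under $f$. Here we follow pairs of leftmost sections through the perfect fits of $\varphi$.

After that, each crossing determines a geodesic of $\HH^3$, and these geodesics assemble into an expansive flow. Building a flow from the linked pairs of two laminations is an idea of Frankel--Landry \cite{FL}, who start from a quasigeodesic flow. It also appears in work of Calegari--Loukidou \cite{CL}, whose flows have no perfect fits. Our flow space is an analogue of Guirardel's core \cite{Gui}.

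\subsection*{Outline of paper}
Section \ref{sec:back} collects the results we use. Section \ref{sec:gaps} constructs the laminations, and Section \ref{sec:fibers} computes the fibers of $f$. Section \ref{sec:cross} rules out crossings within a fiber. Section \ref{sec:proof} builds $\psi$ and proves the results above.

\subsection*{Future directions}
To settle \cite[Question 1.3]{Buc} in full, it remains to put a dynamic blowup of $\psi$ in transverse position. The leaves in Theorem \ref{thm:main}(2) indicate what the shadow of each leaf of $W^u$ should be.

\section{Background}\label{sec:back}

\subsection{The orbit space and its master sets}
Let $\orb$ be the orbit space of $\varphi$, and let $\partial\orb$ be its ideal circle \cite{Fen12}. We draw unstable leaves horizontally, pointing right, and stable leaves vertically, pointing up. The group $\Gamma$ preserves these directions. The letters $\lambda,\mu,\nu,\kappa$ denote unstable leaves. The words ``by symmetry'' refer to reversing both directions. This preserves $\C$, and it exchanges the signs $+$ and $-$ used below.

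Let $\LL$ be the unstable leaf space. We write $\lambda<\mu$ if an upward interval leads from $\lambda$ to $\mu$. Two leaves \defn{branch from above} (or \defn{below}) if they are distinct limits of one decreasing (or increasing) sequence. Any two leaves are joined by a \defn{zigzag path}, which consists of possibly degenerate intervals going alternately up and down. It turns from up to down by a jump between leaves that branch from above, and from down to up by a jump between leaves that branch from below. Each $\lambda$ bounds two closed \defn{half-spaces} of $\LL$, the upper one $U_\lambda$ and the lower one $D_\lambda$. They meet only in $\lambda$.

A stable and an unstable leaf make a \defn{perfect fit} if rays in them are two sides of a product rectangle whose common corner is missing. We call the fit NE, NW, SE or SW according to the missing corner. For example, if $\ell$ and $\mu$ make a SW fit, then the stable leaves just right of $\ell$ cross $\mu$, and the unstable leaves just above $\mu$ cross $\ell$.

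The flow $\varphi$ is quasigeodesic \cite{Fen22}. The \defn{root} of a stable (or unstable) leaf is the common forward (or backward) endpoint of its orbits in $S^2_\infty$. Both endpoint maps extend continuously to $\partial\orb$, where they agree with a map $e$ \cite{Fra15}. The \defn{master set} $\X_z$ is the set of leaves with root $z$. We use the following facts from \cite{Fra18,Fen98,Fen12,Fen16}; see also \cite[Section 2]{Buc}.
\begin{enumerate}[label=(M\arabic*)]
\item $\X_z$ is a finite set of disjoint leaves, connected through perfect fits. It contains every leaf with an ideal point in $e^{-1}(z)$. If $\X_z\neq\varnothing$, then $e^{-1}(z)$ is the set of ideal points of its leaves. Otherwise $e^{-1}(z)$ is one point.
\item If two stable leaves share an ideal point, then some unstable leaf also ends there.
\item The stabilizer of a leaf is trivial or infinite cyclic. A nontrivial element of it has exactly one fixed point on the leaf, which is attracting or repelling.
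\end{enumerate}
Call $z\in S^2_\infty$ \defn{periodic} if it is fixed by a nontrivial element of $\Gamma$. The next lemma is proved by a limiting argument of the kind used in \cite{Fen98}.

\begin{lemma}\label{lem:periodic}
If some leaf crosses two leaves of $\X_z$, then $z$ is periodic.
\end{lemma}

\begin{proof}
After reversing time if necessary, a stable leaf $k$ crosses $\mu\neq\mu'$ in $\X_z$. The orbits $k\cap\mu$ and $k\cap\mu'$ are quasigeodesics with backward endpoint $z$. Choose points $x_n$ and $x_n'$ on them that tend to $z$ and stay a bounded distance apart in $\HH^3$. Their distance within the weak stable leaf tends to infinity. Pass to a subsequence, and choose $g_n\in\Gamma$ with $g_nx_n\to x$ and $g_nx_n'\to x'$.

Let $c$ and $c'$ be the stable leaves of $x$ and $x'$. They are distinct, since otherwise a path from $x$ to $x'$ in $c$ would lift to paths of bounded length from $g_nx_n$ to $g_nx_n'$ in $g_nk$. As $g_nk$ converges to both, they are nonseparated. For large $n$, the leaves $g_n\mu$ and $g_n\mu'$ therefore both cross all stable leaves close to $c$ on one side. The leaf $g_n\mu$ crosses $c$. The leaf $g_n\mu'$ does not, because it crosses $c'$.

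Thus $g_n^{-1}c$ is one of the at most two endpoints of the interval of stable leaves that cross both $\mu$ and $\mu'$. We may assume that it is a fixed leaf $b$. Then the $g_n^{-1}$ lie in one coset of the cyclic stabilizer of $b$, so the $x_n$ stay near one orbit of this stabilizer. Hence the stabilizer is nontrivial and fixes $z$.
\end{proof}

\subsection{The leftmost universal circle}
By \cite[Theorem C]{BT}, we may write the ideal circle of $\lambda$ as $\partial\lambda=\lambda\cup\{\infty_\lambda\}$. We orient it like $\lambda$, so the right end of $\lambda$ lies just to the left of $\infty_\lambda$. The circle bundle $E_\infty\to\LL$ is the union of $\orb$ and the continuous \defn{nonmarker section} $\lambda\mapsto\infty_\lambda$. The \defn{markers} are the stable leaves. A marker that crosses the leaves just above or just below $\mu$, but not $\mu$ itself, converges to $\infty_\mu$.

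A continuous section is \defn{admissible} if it crosses no marker. It then follows any marker that it meets. The nonmarker section is admissible. Over an interval of $\LL$ the bundle is a cylinder, and we compare sections by lifting them to its universal cover.

Define $i\colon E_\infty\to S^2_\infty$ by sending a point of a marker to the root of that marker, and $\infty_\lambda$ to the root of $\lambda$. On each $\partial\lambda$ this map is continuous, and it is finite-to-one by (M1). We need the following properties of $\C$.

\begin{enumerate}[label=(C\arabic*)]
\item The points of $\C$ are admissible sections over $\LL$. The maps $\pi_\lambda(s)=s(\lambda)$ are monotone surjections that vary continuously with $\lambda$ \cite{CD}.

\item Each $\zeta\in\partial\lambda$ lies on a \defn{special section} $s_\zeta\in\C$, which depends equivariantly on $\zeta$. Among admissible sections through $\zeta$, it is leftmost over each interval $[\lambda,\mu]$ and rightmost over each interval $[\mu,\lambda]$ \cite{CD}.

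\item Write $\lambda\in\lu(s)$ if $s$ agrees with $s_{s(\lambda)}$ on all $\mu\geq\lambda$. Write $\lambda\in\rd(s)$ if it does so on all $\mu\leq\lambda$. Then $\lu(s)$ is closed upward, $\rd(s)$ is closed downward, and together they cover $\LL$. Two leaves branching from above are not both in $\lu(s)$, and two leaves branching from below are not both in $\rd(s)$. Membership in each set is constant along any marker contained in $s$. If $\lambda$ is in both sets, then $s=s_{s(\lambda)}$ \cite[Lemmas 4.8--4.11 and 4.18]{Buc}.

\item A section that is not special is \defn{based} at an end $\varepsilon$ of $\LL$. This means that $\lambda\in\lu(s)$ whenever $\varepsilon$ is not in $U_\lambda$, and $\lambda\in\rd(s)$ whenever $\varepsilon$ is not in $D_\lambda$ \cite[Proposition 4.4]{Buc}. As $\lambda$ runs along a zigzag ray to $\varepsilon$, the half-planes it bounds on the side of $\varepsilon$ shrink to a point $\bar\varepsilon\in\partial\orb$, and $i(\partial\lambda)$ shrinks to $e(\bar\varepsilon)$. The point $\bar\varepsilon$ determines $\varepsilon$ if no unstable leaf ends there \cite[Lemmas 3.4, 3.6 and 6.3]{Buc}.

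\item The formulas $f(s_\zeta)=i(\zeta)$, and $f(s)=e(\bar\varepsilon)$ for $s$ based at $\varepsilon$, define a continuous equivariant surjection $f\colon\C\to S^2_\infty$ \cite[Theorem 6.1]{Buc}.
\end{enumerate}
By (C3), $s_\zeta$ does not change as $\zeta$ moves along a marker $\ell$. We denote this section by $\sigma(\ell)$. For an unstable leaf we put $\sigma(\lambda)=s_{\infty_\lambda}$. Thus $\sigma$ maps $\X_z$ into $f^{-1}(z)$.

\subsection{Spheres, flows and compactifications}
We use three general theorems.
\begin{enumerate}[label=(T\arabic*)]
\item An upper semicontinuous decomposition of $S^2$ into proper nonseparating continua has quotient $S^2$ \cite{Moo}.
\item A nonsingular expansive flow on a closed 3-manifold is pseudo-Anosov \cite{IM,Pat}.
\item The compactification of the orbit space of a pseudo-Anosov flow by its ideal circle is the only disk compactification with these properties: every ray of a leaf converges, each boundary point is the limit of at most countably many ends of leaves, and each boundary arc contains the limits of uncountably many \cite[Theorem 3]{Bon}.
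\end{enumerate}

\section{Gaps and laminations}\label{sec:gaps}

Say that $s\in\C$ is \defn{extremal} on a half-space bounded by $\lambda$ if it agrees there with $s_{s(\lambda)}$.

\begin{lemma}\label{lem:ext}
Let $s\in\C$.
\begin{enumerate}
\item If $\nu\in\lu(s)$ and $\nu,\nu'$ branch from above, then $s(\nu')=\infty_{\nu'}$ and $\nu'\in\rd(s)\ssm\lu(s)$. The symmetric statement also holds.
\item The section $s$ is extremal on $U_\lambda$ exactly when $\lambda\in\lu(s)$, and on $D_\lambda$ exactly when $\lambda\in\rd(s)$.
\item If $s$ is extremal on a half-space, then it is extremal on every smaller half-space.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), we have $\nu'\in\rd(s)\ssm\lu(s)$ by (C3). A marker through $s(\nu')$ would cross leaves above $\nu$, which lie in $\lu(s)$. This would force $\nu'\in\lu(s)$, so there is no such marker.

Now let $\lambda\in\lu(s)$, and follow a zigzag path from $\lambda$ into $U_\lambda$. By (1) and induction, its upward intervals lie in $\lu(s)$, its downward intervals lie in $\rd(s)$, and $s$ takes the nonmarker value after each jump. So $s(\lambda)$ determines $s$ along the path. The same reasoning applies to $s_{s(\lambda)}$, so the two sections agree on $U_\lambda$. With the symmetric argument, this proves (2) and (3).
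\end{proof}

In particular, if $\zeta\in\partial\mu$, then $s_\zeta$ is extremal on every half-space that misses $\mu$ or is bounded by $\mu$.

For $\zeta\in\partial\lambda$, write $\pi_\lambda^{-1}(\zeta)=[a_\zeta,b_\zeta]$, listed from left to right. Put
\[
G^-(\zeta)=[a_\zeta,s_\zeta],\qquad G^+(\zeta)=[s_\zeta,b_\zeta].
\]
The pair of endpoints of $G^\pm(\zeta)$ is a \defn{gap chord} of sign $\pm$. It may be degenerate.

\begin{lemma}\label{lem:gap}
The arc $G^-(\zeta)$ consists of the sections that agree with $s_\zeta$ on $U_\lambda$. The arc $G^+(\zeta)$ consists of those that agree with $s_\zeta$ on $D_\lambda$. Moreover,
\[
f(a_\zeta)=f(s_\zeta)=f(b_\zeta)=i(\zeta).
\]
\end{lemma}

\begin{proof}
Let $s\in G^-(\zeta)$. Over any interval $[\lambda,\mu]$, the section $s$ lies weakly left of $s_\zeta$ by (C1), and weakly right of it by (C2). So $\lambda\in\lu(s)$, and $s$ agrees with $s_\zeta$ on $U_\lambda$. The case of $G^+(\zeta)$ is symmetric. Only $s_\zeta$ agrees with $s_\zeta$ on both half-spaces, so the descriptions are exact.

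The points $a_\zeta$ and $b_\zeta$ are the limits of $s_\eta$ as $\eta\in\partial\lambda$ tends to $\zeta$ from the left and from the right. The last claim follows from continuity of $f$ and of $i|_{\partial\lambda}$.
\end{proof}

It follows that every nontrivial class of the relation ``agree on $D_\lambda$'' is one of the arcs $G^+(\zeta)$. The same holds for $U_\lambda$ and $G^-$. Two chords \defn{cross} if their endpoints are four distinct points that alternate around $\C$.

\begin{lemma}\label{lem:unlinked}
Gap chords of the same sign do not cross.
\end{lemma}

\begin{proof}
By symmetry, consider arcs $G$ and $G'$ that are classes of agreement on $D_\lambda$ and $D_\mu$. If one half-space contains the other, the arcs are nested or disjoint. If the half-spaces cover $\LL$, the arcs share at most one point.

In the remaining case the half-spaces are disjoint. The zigzag path from $\lambda$ to $\mu$ starts upward and ends downward. Its first jump joins leaves $\nu,\nu'$ that branch from above, with $D_\lambda\subset D_\nu$ and $D_\mu\subset D_{\nu'}$. We claim that
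\[
\C=G^+(\infty_\nu)\cup G^+(\infty_{\nu'}).
\]
If $\nu$ or $\nu'$ is in $\lu(s)$, then $s$ lies in this union by Lemma \ref{lem:ext}(1). Otherwise both are in $\rd(s)$. Since $\orb$ is Hausdorff, $s$ takes the nonmarker value on at least one of them, and the claim follows.

So $\C$ is covered by one class $G_0$ for $D_\lambda$ and one class $G_0'$ for $D_\mu$. If $G\neq G_0$, then $G\subset G_0'$, so $G$ is contained in $G'$ or disjoint from it. The case $G'\neq G_0'$ is the same. Otherwise $G\cup G'=\C$. In no case do the chords cross.
\end{proof}

The finiteness of the fibers of a Cannon--Thurston map is due to Fenley--Mann--Potrie \cite{FMP}. We need a quantitative form. Fix a metric on $\C$, a point $o\in\HH^3$, and a number $R>\operatorname{diam}M$.

\begin{lemma}\label{lem:expand}
There is $c>0$ with the following property. Let $x_t$ be a geodesic ray to $z$, and choose $g_t\in\Gamma$ with $d(g_tx_t,o)\leq R$. Then any two distinct points of $f^{-1}(z)$ have $g_t$-images at least $c$ apart for all large $t$. In particular, the fibers of $f$ have uniformly bounded cardinality.
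\end{lemma}

\begin{proof}
The map $f$ is not constant on any arc. Indeed, some $\pi_\lambda$ is nonconstant on the arc, so the arc contains $s_\eta$ for an interval of points $\eta\in\partial\lambda$, and $i|_{\partial\lambda}$ is finite-to-one.

Let $J$ be either arc between the two given points, and choose $w\in f(J)\ssm\{z\}$. For large $t$, the geodesic from $g_tw$ to $g_tz$ passes within $R+1$ of $o$. So $f(g_tJ)$ has visual diameter bounded below in terms of $R$. Uniform continuity of $f$ now gives $c$.
\end{proof}

Let $\Lambda^\pm$ be the closure of the set of gap chords of sign $\pm$, together with all degenerate chords. Let $\sim^\pm$ be the equivalence relation that it generates. We call its classes \defn{$\pm$ classes}. Each class lies in a fiber of $f$, so classes have bounded size, and therefore $\sim^\pm$ is a closed relation.

Regard $\C$ as the boundary of a round Euclidean disk $\DD$. The \defn{hull} of a class is its convex hull. By Lemma \ref{lem:unlinked}, distinct classes of the same sign have disjoint hulls.

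\section{The fibers of the Cannon--Thurston map}\label{sec:fibers}

\subsection{Perfect fits and special sections}
The four kinds of perfect fit behave in two different ways.

\begin{lemma}\label{lem:fit}
\leavevmode
\begin{enumerate}
\item Suppose that $\ell$ crosses the leaves just above $\mu$, but not $\mu$. Then $\sigma(\mu)$ contains $\ell$ if and only if $\ell$ and $\mu$ make a SE fit, and in that case $\sigma(\ell)=\sigma(\mu)$. The same holds with ``below'' and ``NW''.
\item If $\ell$ and $\mu$ make a NE fit, then $\sigma(\ell)$ and $\sigma(\mu)$ are distinct and are joined by at most two gap chords of sign $-$. The same holds for a SW fit, with sign $+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Over a short interval $[\mu,\nu]$, the set $\ell\cup\{\infty_\mu\}$ is an admissible section. So $\sigma(\mu)$ lies weakly left of it. Fix a marker $k$ that crosses $\mu$.

Suppose the fit is SE. We can choose $k$ so that all markers between $k$ and $\ell$ cross $\mu$. Near $\mu$, the section $\sigma(\mu)$ lies to the right of $k$, and it contains none of those markers. So it contains $\ell$.

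Conversely, suppose that $\sigma(\mu)$ contains $\ell$. Then $\ell$ lies to the left of the nonmarker section. The markers just left of $\ell$ are therefore trapped between $k$ and $\ell$ all the way down to the level $\mu$. By (C2), none of them converges to $\infty_\mu$. So they cross $\mu$, and we have a SE fit.

In this situation, $\sigma(\ell)$ and $\sigma(\mu)$ agree on $U_\nu$ for all $\nu$ just above $\mu$, since both are extremal there. By continuity they agree at $\mu$, and at each $\mu'$ branching from above with $\mu$. Both are extremal on $D_\mu$ and on each $D_{\mu'}$. These half-spaces together with the $U_\nu$ cover $\LL$, so the sections are equal.

(2) The sections are distinct by (1). Let $\nu$ cross $\ell$ at $\eta$. As a stable leaf $k$ approaches $\ell$ from the left, $k\cap\nu$ tends to $\eta$ from the left, and $k\cap\mu$ tends to $\infty_\mu$ from the left. Hence $\sigma(k)$ converges both to $a_\eta$ and to $a_{\infty_\mu}$. The chords of $G^-(\eta)$ and $G^-(\infty_\mu)$ join this point to $\sigma(\ell)$ and $\sigma(\mu)$. The SW case is symmetric.
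\end{proof}

\begin{lemma}\label{lem:special}
If $\X_z\neq\varnothing$, then $f^{-1}(z)=\sigma(\X_z)$.
\end{lemma}

\begin{proof}
Every special section in the fiber lies in $\sigma(\X_z)$. Suppose that $s\in f^{-1}(z)$ is not special, and is based at $\varepsilon$. By (M1), $\bar\varepsilon$ is an ideal point of a leaf of $\X_z$. That leaf is not unstable. Otherwise all leaves far along the ray to $\varepsilon$ would also end at $\bar\varepsilon$, and $\X_z$ would be infinite.

By (M2), exactly one leaf $\ell$ ends at $\bar\varepsilon$, and it is stable. It crosses all leaves far along the ray. By symmetry, assume that $\bar\varepsilon$ is its top end. Every leaf crossing $\ell$ then belongs to $\rd(s)$.

Suppose that $s$ does not contain $\ell$. Then $s$ meets the nonmarker section at arbitrarily high levels along $\ell$, since otherwise it would contain a second marker ending at $\bar\varepsilon$. Fix a leaf $\lambda$ crossing $\ell$, and let $k$ cross $\lambda$ to the left of $\ell$. The marker $k$ does not end at $\bar\varepsilon$, so it converges to the nonmarker section at some level along $\ell$.

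Start at a higher level where $s$ meets the nonmarker section. Follow the nonmarker section down, and then follow $k$. This is an admissible section, so by (C2) the point $s(\lambda)$ lies between $k$ and $\ell$. Letting $k$ tend to $\ell$ gives $s(\lambda)\in\ell$, a contradiction.

Thus $s$ contains $\ell$, and it agrees with $\sigma(\ell)$ on $D_\lambda$ for every $\lambda$ crossing $\ell$. These half-spaces exhaust $\LL$. So $s=\sigma(\ell)$, contrary to assumption.
\end{proof}

\subsection{The remaining fibers}

\begin{lemma}\label{lem:ends}
If $\X_z=\varnothing$, then any two consecutive points of $f^{-1}(z)$ are joined by a chord of $\Lambda^+\cup\Lambda^-$.
\end{lemma}

\begin{proof}
By (M1) and (C4), all points of the fiber are based at one end $\varepsilon$. Let $(a,b)$ be a complementary arc of the fiber with $a\neq b$, and let $J\subset(a,b)$ be a compact arc. Take $\lambda$ far along a ray to $\varepsilon$, and let $H$ be the half-space of $\lambda$ that contains $\varepsilon$.

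The set $i(\partial\lambda)$ is close to $z$, so it misses $f(J)$. Hence $J$ contains no $s_\zeta$ with $\zeta\in\partial\lambda$. It follows that $J$ lies in a single half-open arc $G^\pm(\zeta)\ssm\{s_\zeta\}$. All sections in this arc are extremal on the same half-space of $\lambda$, and not on the other.

A fixed point of $J$ is not based at $\varepsilon$, so it is extremal on $H$ once $\lambda$ is far enough. On the other hand, $a$ and $b$ are extremal on the opposite half-space. So they are not in the half-open arc, and
\[
J\subset G^\pm(\zeta)\subset[a,b].
\]
As $J$ exhausts $(a,b)$, these gap chords converge to $\{a,b\}$.
\end{proof}

\subsection{The laminations fill}
By (M1) and the last three lemmas, the relations $\sim^+$ and $\sim^-$ together generate the relation $f(s)=f(s')$. A \defn{cycle} is a sequence of distinct points $x_1,\dots,x_{2m}$, with $m\geq1$, such that
\[
x_1\sim^+x_2\sim^-x_3\sim^+\cdots\sim^+x_{2m}\sim^-x_1.
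\]

\begin{proposition}\label{prop:fill}
There are no cycles. For each sign, the hulls of the classes partition $\DD$.
\end{proposition}

\begin{proof}
Glue two copies $\DD^\pm$ of $\DD$ along $\C$ to form a sphere $\Sigma$. Draw the hulls of the $\pm$ classes in $\DD^\pm$. Let $E_z$ be the union of the hulls of the classes in $f^{-1}(z)$, and let $E=\bigcup_zE_z$. Since both relations are closed, $E$ is compact and $f$ extends to a continuous map $E\to S^2_\infty$ with fibers $E_z$. These fibers are connected. Hence $E\ssm E_z$, the preimage of a connected set, is connected.

A shortest cycle in $f^{-1}(z)$ would give a Jordan curve in $E_z$ that crosses $\C$ at each $x_j$. Both sides of this curve would contain points of $\C\ssm f^{-1}(z)$, which is impossible. So there are no cycles, and each $E_z$ is contractible.

Collapse each $E_z$ to a point. By (T1), the quotient of $\Sigma$ is a sphere. It contains the image of $E$, which is homeomorphic to $S^2_\infty$. By invariance of domain, $E=\Sigma$.
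\end{proof}

\begin{corollary}\label{cor:tree}
\leavevmode
\begin{enumerate}
\item A $+$ class and a $-$ class share at most one point.
\item Suppose that $\X_z\neq\varnothing$. Each $+$ class in $f^{-1}(z)$ is connected by the pairs $\{\sigma(\ell),\sigma(\mu)\}$ arising from SW fits, and each $-$ class by those arising from NE fits. Each class is also connected by gap chords of its own sign.
\item If $\X_z=\varnothing$, then $f^{-1}(z)$ does not contain nontrivial classes of both signs.
\item Fix metrics on the spaces $\C/{\sim^\pm}$. There is $\delta_0>0$ such that, in any fiber whose points are at least $c$ apart, distinct classes of the same sign are at least $\delta_0$ apart.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) says that there is no cycle with $m=1$.

For (2), Lemmas \ref{lem:fit} and \ref{lem:special} show that the stated pairs connect the whole fiber. A simple path of such pairs between two points of one class cannot use the opposite sign, since this would produce a cycle. Each pair is joined by gap chords of its own sign.

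If (3) failed, some point $y$ would lie in nontrivial classes of both signs. By Lemma \ref{lem:ends}, the set $f^{-1}(z)\ssm\{y\}$ is connected by chords, so we would obtain a cycle through $y$.

For (4), two distinct $-$ classes in one fiber are joined by a path $x_1\sim^+x_2\sim^-\cdots\sim^+x_{2m}$ of distinct points and bounded length. Suppose that (4) fails for the sign $-$. A limit of such paths still has distinct points, and it satisfies $x_{2m}\sim^-x_1$. This is a cycle. The other sign is symmetric.
\end{proof}

\section{Crossing chords have distinct images}\label{sec:cross}

We first record how special sections pass between consecutive periodic leaves.

\begin{lemma}\label{lem:step}
Suppose that $g\neq1$ fixes $\mu<\mu'$ and no leaf between them. Let $p\in\mu$ and $p'\in\mu'$ be its fixed points, with stable leaves $\ell$ and $\ell'$. Then $i(p)=i(\infty_{\mu'})$ and $i(\infty_\mu)=i(p')$ are the two fixed points of $g$ in $S^2_\infty$. Moreover, one of the following holds.
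\begin{enumerate}[label=(\alph*)]
\item $\sigma(\mu)=\sigma(\ell')$ and $\sigma(\ell)=\sigma(\mu')$.
\item Both $\sigma(\mu)$ and $\sigma(\ell)$ pass through $\infty_{\mu'}$, and neither equals $\sigma(\mu')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance and (M3), the leaves of $[\mu,\mu']$ crossed by $\ell$ are those in $[\mu,\mu')$. Those crossed by $\ell'$ are the ones in $(\mu,\mu']$. So $g$ contracts one of $\ell,\ell'$ and expands the other. It therefore translates the orbits $p$ and $p'$ in opposite directions, which proves the first claim. In particular, $\sigma(\mu)\neq\sigma(\mu')$.

The sections $\sigma(\mu)$ and $\sigma(\ell)$ are $g$-invariant, so their values at $\mu'$ lie in $\{p',\infty_{\mu'}\}$. Since $\ell\neq\ell'$, the value of $\sigma(\ell)$ is $\infty_{\mu'}$.

Suppose that $\sigma(\mu)$ passes through $p'$. Then it contains $\ell'$. By Lemma \ref{lem:fit}, $\ell'$ makes a SE fit with $\mu$, and $\sigma(\mu)=\sigma(\ell')$. The stable leaves that cross both $\mu$ and $\mu'$ form a nonempty $g$-invariant interval containing neither $\ell$ nor $\ell'$. They must fill the right half of $\mu$ and the left half of $\mu'$. So $\ell$ makes a NW fit with $\mu'$, and (a) holds.

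By symmetry, $\sigma(\ell)=\sigma(\mu')$ also implies (a). In the remaining case, (b) holds.
\end{proof}

The next lemma is the main point of the paper.

\begin{lemma}\label{lem:key}
Let $\ell,\mu\in\X_z$ make a SW fit, and put $u=\sigma(\mu)$ and $v=\sigma(\ell)$. Let $\zeta\in\partial\lambda$ satisfy $i(\zeta)=z$. Then the half-open arc $I=[a_\zeta,s_\zeta)$ contains both of $u,v$ or neither.
\end{lemma}

\begin{proof}
The arc $I$ consists of the sections through $\zeta$ for which $\lambda\in\lu\ssm\rd$. By (C3), it does not change when $\zeta$ slides along a marker. If $z$ is periodic, choose $g\neq1$ that fixes every leaf of $\X_z$. After sliding, we may then assume that $g$ fixes $\lambda$. Note that $u$ does not contain $\ell$, by Lemma \ref{lem:fit}(1).

The section $u$ is special at $\mu$, and $v$ is special at the leaves just above $\mu$. If $\mu\in U_\lambda$, then both are extremal on $D_\lambda$, so neither is in $I$. We may therefore assume that $\mu\notin U_\lambda$.

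Say that $u$ and $v$ have \defn{merged} at $\kappa$ if $u(\kappa)=v(\kappa)$ and $\kappa\in\lu\ssm\rd$ for both. If they have merged at some $\kappa\leq\lambda$, then they have merged at $\lambda$, and the lemma follows.

\smallskip\noindent\emph{Case 1: $\lambda$ is not above $\mu$.}
The zigzag path from $\mu$ to $\lambda$ contains a jump and ends going upward. Its last jump goes from a leaf $\kappa'$ to a leaf $\kappa\leq\lambda$. These leaves branch from below, and $\mu\in U_{\kappa'}$. So $\kappa'\in\rd(u)\cap\rd(v)$. By Lemma \ref{lem:ext}(1), the sections have merged at $\kappa$.

\smallskip
In the remaining cases $\lambda>\mu$, and every leaf above $\mu$ lies in $\lu(u)\cap\lu(v)$.

\smallskip\noindent\emph{Case 2: $z$ is periodic.}
Let $\mu=\mu_0<\mu_1<\dots<\mu_m=\lambda$ be the leaves of $[\mu,\lambda]$ fixed by $g$. On each $\partial\mu_j$, the element $g$ has two fixed points, and $i$ maps exactly one of them to $z$. Say that $u$ and $v$ are \defn{apart} at $\mu_j$ if one of them is the special section at this point and the other passes through the other fixed point. If they are apart at $\lambda$, then neither is in $I$. We show by induction that at each $\mu_j$ with $j\geq1$ they are apart or have merged.

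Let $p_1\in\mu_1$ be the fixed marker point. By Lemma \ref{lem:step}, $i(p_1)=z$. Both $\ell$ and the marker through $p_1$ cross all leaves of $(\mu_0,\mu_1)$. So at most one of $u,v$ passes through $p_1$.
\begin{itemize}
\item If $v$ does, then $p_1\in\ell$ and $v=s_{p_1}$. The sections are apart.
\item If $u$ does, then $u=s_{p_1}$ by Lemma \ref{lem:step}. The sections are apart.
\item Otherwise both pass through $\infty_{\mu_1}$. Neither is special there, since $i(\infty_{\mu_1})\neq z$. They have merged.
\end{itemize}

Now suppose that they are apart at $\mu_j$. Above $\mu_j$ they follow the two special sections at the fixed points of $\partial\mu_j$. Apply Lemma \ref{lem:step} to $\mu_j<\mu_{j+1}$. In case (a), they are apart at $\mu_{j+1}$.

In case (b), both pass through $\infty_{\mu_{j+1}}$. The one that was special at $\mu_j$ is not special at $\mu_{j+1}$. The other was not special at $\mu_j$, because its image under $f$ is $z$. So neither $\mu_j$ nor $\mu_{j+1}$ lies in its set $\rd$. Thus the sections have merged at $\mu_{j+1}$.

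\smallskip\noindent\emph{Case 3: $z$ is not periodic.}
By Lemma \ref{lem:periodic} and (M1), each circle $\partial\nu$ contains at most one point of $i^{-1}(z)$. If $\ell$ crosses $\lambda$, it follows that $\zeta\in\ell$. Then $v=s_\zeta$ and $u(\lambda)\neq\zeta$, so neither section is in $I$.

Otherwise, let $\kappa\in(\mu,\lambda]$ be the first leaf not crossed by $\ell$. Since the master set is connected, $\partial\kappa$ contains a point of $i^{-1}(z)$. This is not a marker point, for then the leaves just below $\kappa$ would cross two leaves of $\X_z$. So $\kappa\in\X_z$.

Take a leaf $\nu$ just below $\kappa$, and move along $\nu$ toward $\ell$, starting from a marker that crosses $\kappa$. The first marker that misses $\kappa$ makes a perfect fit with $\kappa$. It lies in $\X_z$, so it equals $\ell$. This fit is not NW, since then the stable leaves just right of $\ell$ would cross both $\mu$ and $\kappa$. So it is NE.

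Lift to the universal cover of the cylinder over $[\mu,\kappa]$. Let $N_j$, for $j\in\mathbb Z$, be the lifts of the nonmarker section from left to right. Because its fits are SW and NE, a lift of $\ell$ runs from $N_{-1}$ at level $\mu$ to $N_0$ at level $\kappa$. The lift of $u$ starting on $N_0$ stays weakly left of $N_0$ by (C2), and it cannot cross this lift of $\ell$. Therefore
\[
u(\kappa)=\infty_\kappa=v(\kappa).
\]
We have $v\neq\sigma(\kappa)$ by Lemma \ref{lem:fit}(2). If $u=\sigma(\kappa)$, then $u$ is special at every $\nu\in(\mu,\kappa)$. This gives $i(u(\nu))=z$, and hence $u(\nu)\in\ell$, which is false. So $u$ and $v$ have merged at $\kappa$.
\end{proof}

\begin{proposition}\label{prop:cross}
Let $A$ be a $+$ class and $B$ a $-$ class with $f(A)=f(B)$. Then their hulls are disjoint or meet in a single point of $\C$.
\end{proposition}

\begin{proof}
Put $z=f(A)$. If $\X_z=\varnothing$, then one of the two classes is a point by Corollary \ref{cor:tree}(3), and there is nothing to prove. Assume that $\X_z\neq\varnothing$.

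By Corollary \ref{cor:tree}(2) and Lemma \ref{lem:key}, the class $A$ is contained in, or disjoint from, each arc $[a_\zeta,s_\zeta)$ with $i(\zeta)=z$. So no gap chord of $B$ crosses a chord joining two points of $A$. By symmetry, the same holds with $A$ and $B$ exchanged.

Since $|A\cap B|\leq1$, it suffices to exclude distinct alternating points $a,a'\in A$ and $b,b'\in B$. Given such points, either $a,a'\notin B$ or $b,b'\notin A$. By symmetry, assume the former. A path of gap chords in $B$ from $b$ to $b'$ avoids $a$ and $a'$. One of its chords therefore crosses $\{a,a'\}$, a contradiction.
\end{proof}

\section{Proving the main theorem}\label{sec:proof}

\subsection{The flow space}
By Proposition \ref{prop:fill}, each point of $\DD$ lies in the hull of one $+$ class and one $-$ class. Call the intersection of these two hulls a \defn{cell}. The cells are convex, and they form an upper semicontinuous decomposition of $\DD$. By Proposition \ref{prop:cross}, a cell that meets $\C$ is a single point.

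Let $K$ be the quotient. Apply (T1) to the sphere obtained by attaching a second disk along $\C$. The Schoenflies theorem then shows that $K$ is a closed disk with boundary $\C$. Let $P$ be its interior.

For $p\in K$, write $A^\pm(p)$ for its two classes. The map $(A^+,A^-)$ embeds $K$ in $(\C/{\sim^+})\times(\C/{\sim^-})$. Its image is the set of pairs whose hulls meet. This condition depends only on the circular order, so $\Gamma$ acts on $K$, extending its action on $\C$. Define continuous equivariant maps
\[
e_{\mathrm{for}}=f\circ A^-,\qquad e_{\mathrm{back}}=f\circ A^+
\]
from $K$ to $S^2_\infty$. Both equal $f$ on $\C$. By Proposition \ref{prop:cross}, they differ at every point of $P$.

\subsection{The flow}
Let $\widetilde N\subset P\times\HH^3$ be the set of pairs $(p,x)$ such that $x$ lies on the geodesic from $e_{\mathrm{back}}(p)$ to $e_{\mathrm{for}}(p)$. This is a line bundle over $P$, so it is homeomorphic to $\R^3$. Moving $x$ forward at unit speed defines a flow $\psi$ that commutes with $\Gamma$.

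The projection $\widetilde N\to\HH^3$ is equivariant. It is also proper. Indeed, if $p_n\to s\in\C$, then both endpoints of the corresponding geodesics tend to $f(s)$. Hence $\Gamma$ acts freely, properly and cocompactly on $\widetilde N$.

The quotient is a closed irreducible 3-manifold, homotopy equivalent to $M$. By \cite{GMT} and Mostow rigidity, the homotopy equivalence is homotopic to a homeomorphism. We may thus regard $\psi$ as a nonsingular flow on $M$. It is quasigeodesic by construction, and its orbit space is $P$.

\begin{proposition}\label{prop:expansive}
The flow $\psi$ is expansive, and hence pseudo-Anosov.
\end{proposition}

\begin{proof}
Fix an invariant metric on $\widetilde N$, and let $\delta>0$ be small. Suppose that two orbits in $M$ stay $\delta$-close for all time, after reparametrization. They lift to orbits $p,p'\in P$ with the same property. The corresponding oriented geodesics have nearby tangent vectors for all time, so they coincide.

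Let $z$ be their forward endpoint, and parametrize the geodesic as $x_t$. Choose $g_t$ as in Lemma \ref{lem:expand}. For large $t$, the points of the fiber $g_tf^{-1}(z)$ are at least $c$ apart. If $A^-(p)\neq A^-(p')$, then Corollary \ref{cor:tree}(4) shows that $A^-(g_tp)$ and $A^-(g_tp')$ are at least $\delta_0$ apart.

However, the points $(g_tp,g_tx_t)$ lie in a fixed compact subset of $\widetilde N$. Each is $\delta$-close to a point of the orbit $g_tp'$. For $\delta$ small, independently of the orbits, this contradicts uniform continuity of $A^-$. So $A^-(p)=A^-(p')$. The same argument in backward time gives $A^+(p)=A^+(p')$, and hence $p=p'$.

Nearby points of one orbit of $\widetilde N$ differ by a small flow time. So $\psi$ is expansive, and (T2) applies.
\end{proof}

\subsection{The ideal circle}
For a class $A$ of sign $\pm$ with at least two points, put
\[
T_A=\{p\in P: A^\pm(p)=A\}.
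\]
This is the image of the hull of $A$ with its vertices removed. So it is connected, and its closure in $K$ is $T_A\cup A$.

\begin{lemma}\label{lem:leaves}
The stable leaves of $\psi$ in $P$ are the sets $T_A$ for nontrivial $-$ classes $A$. The unstable leaves are the sets $T_B$ for nontrivial $+$ classes $B$.
\end{lemma}

\begin{proof}
The map $e_{\mathrm{for}}$ is constant on each stable leaf. A fiber of $f$ contains finitely many classes, so $A^-$ is constant on the leaf as well. Thus $T_A$ is a union of stable leaves. Likewise, $T_B$ is a union of unstable leaves.

Near a point $p\in T_A$, every other local stable leaf crosses the unstable leaf of $p$. Since $T_A\cap T_B$ has at most one point, none of these local leaves lies in $T_A$. So each stable leaf in $T_A$ is open in $T_A$, and $T_A$ is a single leaf by connectedness. The unstable case is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
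We verify the conditions of (T3) for $K$. A ray in the leaf $T_A$ is properly embedded in $P$. It accumulates on a connected subset of the finite set $A$, so it converges. Each point of $A$ arises in this way. A point of $\C$ belongs to one class of each sign, so only finitely many ends of leaves converge to it.

Let $J\subset\C$ be an open arc. A point of $J$ has a neighborhood in $K$ whose preimage in $\DD$ lies in the cap cut off by $J$. This neighborhood meets uncountably many stable leaves. Each of them has an ideal point in $J$, because its hull enters the cap.

By (T3), the identity map of $P$ extends to a homeomorphism $\C\cong\partial\orb_\psi$. It is equivariant by continuity.

The endpoint maps of $\psi$ extend continuously to $K$ with boundary value $f$, which proves (1). Part (2) follows from Lemma \ref{lem:leaves}, because $a_\zeta\sim^-s_\zeta\sim^+b_\zeta$.

By the same lemma, the leaf spaces of $\psi$ inject continuously into the Hausdorff spaces $\C/{\sim^\pm}$. So they are Hausdorff. If $\psi$ had no singular orbit, its stable leaf space would be a line. At each end of this line, the arcs cut off by the leaves would shrink to a point of $\C$, since the ideal points of stable leaves are dense. These two points would form a $\Gamma$-invariant set. Its image under $f$ would be a finite invariant subset of $S^2_\infty$, which is impossible. This proves (3).
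\end{proof}

\subsection{Consequences for the two flows}
Corollary \ref{cor:all} is now immediate. The description of the fibers also tells us which closed orbits the two flows share.

\begin{corollary}\label{cor:orbits}
Let $g\in\Gamma$ represent a closed orbit of $\varphi$, and let $z\in S^2_\infty$ be a fixed point of $g$. Some nontrivial power of $g$ fixes an orbit of $\psi$ if and only if $\X_z$ contains a NE or SW fit.
\end{corollary}

\begin{proof}
By Lemmas \ref{lem:fit} and \ref{lem:special}, $\X_z$ contains such a fit exactly when $f^{-1}(z)$ contains a nontrivial class. A power of $g$ then preserves the corresponding leaf of $\psi$, and so fixes an orbit in it. Conversely, an orbit of $\psi$ fixed by a power of $g$ has $z$ as an endpoint. One of its two classes then lies in $f^{-1}(z)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
The two new flows are singular, and $\varphi$ is not. Suppose that the new flows are orbit equivalent by a homeomorphism homotopic to the identity. This induces a homeomorphism $h$ from the leftmost circle to the rightmost circle that commutes with their Cannon--Thurston maps.

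Call a leaf of $\varphi$ \defn{plain} if it makes no perfect fit. Plain leaves of each foliation are dense, since periodic points that are not corners of lozenges are dense \cite[Section 2]{BFM}. By Lemma \ref{lem:special}, the fiber over the root of a plain leaf is a single point. So $h$ matches the sections that a plain leaf defines in the two circles. The plain stable leaves crossing a given unstable leaf appear in the same order in both circles. Hence $h$ preserves orientation.

Choose plain unstable leaves $\lambda<\nu$ that cross a plain stable leaf $k$. The leaf $\lambda$ makes no perfect fit, and $\orb$ has no infinite product region \cite{Fen98}. So on each side of $k$, some marker crosses $\lambda$ but misses $\nu$.

Descend from $\infty_\nu$ along the nonmarker section, and then along the marker on the left. Comparing with this admissible section, (C2) shows that in the leftmost circle $\sigma(\nu)$ meets $\lambda$ to the left of $k$. In the rightmost circle, it meets $\lambda$ to the right of $k$. Thus $\sigma(\lambda),\sigma(\nu),\sigma(k)$ have opposite circular orders in the two circles, a contradiction.
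\end{proof}

\end{document}
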